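\documentclass{amsart}
\usepackage{amssymb}
\usepackage[bbgreekl]{mathbbol}
\usepackage{hyperref}
\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\prism}{\mathbbl{\Delta}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bO}{\overline{\mathcal{O}}}
\newcommand{\bV}{\overline{V}}
\newcommand{\bC}{\overline{C}{}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\hN}{\widehat{\mathcal{N}}}
\newcommand{\tilxi}{\tilde{\xi}}
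\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\can}{\mathrm{can}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cofib}{\mathrm{cofib}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\TC}{\mathrm{TC}}

\begin{document}

\title{Syntomic cohomology and Dieudonn\'e theory in all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over a quasi-syntomic base an effective prismatic $F$-gauge in vector bundles, of arbitrary Hodge--Tate weights, is determined by its syntomic cohomology viewed as a complex of abelian sheaves. The resulting functor is fully faithful, and it is bijective on $\Ext^i$ for $i\leq 2p-4$. This extends the full faithfulness of prismatic Dieudonn\'e theory from the weights $0,1$ to all weights. We deduce a cancellation theorem for the sheaves $\Z_p(n)$. We also deduce that in each even degree the cyclotomic trace is, up to a scalar, the only natural additive map from $p$-adic $K$-theory to Nygaard completed prismatic cohomology.
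\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime. Ansch\"utz and Le Bras \cite{ALB1} identified the cyclotomic trace in degree $2$ with a $q$-logarithm. They deduced that
$$
\log_q([-]_\theta)\colon T_p(R^\times)\to \widehat{\prism}_R^{\varphi=\tilxi}
$$
is bijective for every quasi-regular semiperfectoid $\Z_p^{\mathrm{cycl}}$-algebra $R$. Their purpose was Dieudonn\'e theory. The bijection says that morphisms $\Q_p/\Z_p\to\mu_{p^\infty}$ can be read off from Dieudonn\'e modules, and it is an input to the classification of $p$-divisible groups in \cite{ALB2}.

Our goal is to prove that this full faithfulness holds in every weight, although beyond weight one there are no $p$-divisible groups to work with. We first describe the objects which replace them.

\subsection{$F$-gauges and syntomic cohomology}

Let $X$ be a quasi-syntomic $p$-adic formal scheme. Let $D(X)$ be the derived category of abelian sheaves on its quasi-syntomic site, which may be the big or the small one. The coefficients for syntomic cohomology are the $F$-gauges of Drinfeld and Bhatt--Lurie \cite{Dr,Bh}, that is, complexes on the stack $X^{\mathrm{Syn}}$. In this paper all $F$-gauges are perfect complexes. An $F$-gauge $M$ gives a complex of sheaves
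$$
T(M)\in D(X),\qquad T(M)(R)=R\Gamma(R^{\mathrm{Syn}},M).
$$
For the Breuil--Kisin twists one gets $T(\cO\{n\})=\Z_p(n)$. These complexes are sheaves in degree $0$ by \cite[Theorem 14.1]{BS}. For $n\geq 0$ their sections over a quasi-regular semiperfectoid ring $R$ form the group $K_{2n}(R;\Z_p)$, by \cite{BMS2,CMM}.

We let $\cO\{1\}$ have Hodge--Tate weight $1$, and we call $M$ \emph{effective} if its weights are $\geq 0$. As $\Z_p(n)=0$ for $n<0$, only effective $F$-gauges have a chance of being determined by $T(M)$.

The weights $0,1$ are well understood. Bhatt and Lurie \cite{BL} proved $\Z_p(1)=T_p\mathbb{G}_m$ without using $K$-theory. The functor $T$ identifies vector bundles of weights $0,1$ with Tate modules of $p$-divisible groups \cite{ALB2,GM}. Mondal \cite{Mo} and Madapusi--Mondal \cite{MM} obtained the analogous classification of finite locally free group schemes. All these results concern representable sheaves, and the sheaves attached to higher weights are not representable in general.

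Two earlier works suggest that more should be true. Fontaine and Jannsen, in the introduction to \cite{FJ}, announce a class of $p$-torsion sheaves over a perfect field which contains higher weight analogues of $\Z/p^r$ and $\mu_{p^r}$ and is classified by gauges. The functors between gauges and sheaves are postponed there to later papers, which to our knowledge have not appeared. In the rational, perfectoid setting, Le Bras \cite{LB} and Ansch\"utz--Le Bras \cite[\S 3]{ALB3} recover coherent sheaves on the Fargues--Fontaine curve from the associated Banach--Colmez spaces. We know of no integral result of this kind beyond the weights $0,1$.

\subsection{Main results}

Amplitude means Tor-amplitude, in cohomological degrees. Thus vector bundles have amplitude $[0,0]$.

\begin{theorem}[cf.\ Theorem \ref{thm:main}]\label{thm:A}
Let $M$ be an effective $F$-gauge on $X$ of amplitude $\leq b$, and let $M'$ be any $F$-gauge on $X$ of amplitude $\geq a$. The map
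$$
\Ext^i_{X^{\mathrm{Syn}}}(M,M')\to \Ext^i_{D(X)}(T(M),T(M'))
$$
is bijective for $i<2p-3+a-b$ and injective for $i=2p-3+a-b$.

In particular, for every $p$ the functor $T$ is fully faithful on effective vector bundles. For odd $p$ the essential image of these is stable under extensions, and $T$ is fully faithful on all effective $F$-gauges of amplitude in $[-2,0]$.
\end{theorem}

The right hand side involves no Frobenius, no filtration and no module structure. All of these are recovered by the classical recipe for the Dieudonn\'e module \cite{BBM,ALB2,Mo}. Write $\hN^i$ for the Nygaard filtration on $\widehat\prism$.

\begin{theorem}[cf.\ Theorem \ref{thm:dual}]\label{thm:B}
If $M$ is an effective vector bundle, then the graded sheaf $\bigoplus_{i}\sHom(T(M),\hN^i)$ is the Nygaard completion of the dual of $M$. Moreover, $\sExt^j(T(M),\hN^i)=0$ for $j\leq 2p-4$, $j\neq 0$.
\end{theorem}

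The case of the twists $\cO\{n\}$ is an analogue of Voevodsky's cancellation theorem.

\begin{corollary}\label{cor:cancel}
For $m\geq 0$ and $n\in\Z$ one has
$$
\sHom(\Z_p(m),\Z_p(n))=\Z_p(n-m),\qquad \sExt^j(\Z_p(m),\Z_p(n))=0\quad (0<j\leq 2p-4).
$$
If $p$ is odd, then also $\sHom(\Z/p^r(m),\Z/p^r(n))=\Z/p^r(n-m)$.
\end{corollary}

It follows that the formula of \cite{ALB1} in degree $2$ pins down the cyclotomic trace in all even degrees.

\begin{corollary}\label{cor:trace}
Let $R$ be quasi-regular semiperfectoid, $n\geq 0$ and $m\in\Z$. Every natural additive map
$$
K_{2n}(-;\Z_p)\to\pi_{2m}\TC^-(-;\Z_p)
$$
on quasi-regular semiperfectoid $R$-algebras is the product of the cyclotomic trace with a unique element of $\pi_{2m-2n}\TC^-(R;\Z_p)$. If $R$ is a $\Z_p^{\mathrm{cycl}}$-algebra, the trace is the only natural additive map $K_{2n}(-;\Z_p)\to\widehat\prism$ which sends each product $x_1\cdots x_n$ of elements of $T_p\mathbb{G}_m$ to $\prod_i\log_q([x_i]_\theta)$.
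\end{corollary}

Over a perfect field we obtain an embedding of the kind announced by Fontaine and Jannsen, with complexes of sheaves in place of sheaves.

\begin{corollary}\label{cor:FJ}
Let $k$ be a perfect field of odd characteristic. The functor $T$ is fully faithful on the $\varphi$-gauges of finite type over $W(k)$, torsion or not, which are concentrated in an interval $[-h,0]$ in the sense of \cite{FJ}.
\end{corollary}

In characteristic $p$, every vector bundle gives an honest sheaf after a large twist (Proposition \ref{prop:discrete}). Finally, in small dimension syntomic cohomology in a single weight determines prismatic cohomology.

\begin{corollary}\label{cor:geom}
Let $f\colon Y\to X$ and $f'\colon Y'\to X$ be smooth and proper of relative dimension at most $d\leq p-2$, and let $n\geq d$. Every morphism $Rf_*\Z_p(n)\to Rf'_*\Z_p(n)$ in $D(X)$ comes from a unique morphism between the $F$-gauges given by the prismatic cohomology of $Y$ and $Y'$, and isomorphisms correspond to isomorphisms.
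\end{corollary}

We sketch the proof. The complex $T(M)$ is the fiber of a difference $\can-\varphi$ of two maps between modules over $\A=W(\cO^\flat)$. The first is linear and the second is semilinear. In low degrees, an additive map out of an $\A$-module is a sum of $\varphi^k$-semilinear maps, $k\in\Z$. The terms with $k\neq 0$ then cancel in a telescope. This way of using Frobenius goes back to Breen \cite{Br2} and is the one followed in \cite{LB,ALB3}.

The new difficulty is that $\prism$ is much larger than $\A$. We show that the difference is built from Frobenius twisted polynomial functors of the conormal module. Steinberg's tensor product theorem implies that these admit no linear $\Ext$ groups in degrees below $2p-2$. What remains is to compute linear maps between steps of the Nygaard filtration. We reduce this to the cohomology of symmetric groups, in the spirit of \cite{KN}.

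Three limitations should be stated. For $p=2$ the theorem gives full faithfulness for vector bundles, but not for torsion $F$-gauges. We do not claim that the bound $2p-3$ is optimal, although Breen's higher self-extensions of $\mathbb{G}_a$ \cite{Br1} make it unlikely that a bound can be avoided. And we do not describe the essential image of $T$. Can it be characterized without reference to prismatic cohomology, as it can in the weights $0,1$?

\subsection{Plan of the paper}

Section \ref{sec:gauges} fixes notation. Section \ref{sec:breen} contains the one explicit $\Ext$ computation that we need. Section \ref{sec:poly} proves the vanishing results for polynomial functors, and Section \ref{sec:linear} treats linear maps between Nygaard steps. The theorems and corollaries above are proved in Section \ref{sec:proof}.

\section{$F$-gauges and the Nygaard filtration}\label{sec:gauges}

This section collects the facts from prismatic theory on which the proofs rest. We put
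$$
c:=2p-2.
$$
A map is an \emph{$m$-equivalence} if its cofiber lies in $D^{\geq m}$. This means that it is bijective on $H^i$ for $i<m$ and injective on $H^m$.

Let $\cC_X$ be the category of quasi-regular semiperfectoid rings $R$, of suitably bounded cardinality, with a map $\mathrm{Spf}(R)\to X$. For the small site we require this map to be quasi-syntomic. These rings form a basis of the site \cite[\S 4]{BMS2}.

Fix $R\in\cC_X$ and let $\cC_R$ be the category of $R$-algebras in $\cC_X$. Until Theorem \ref{thm:main} we work with \emph{presheaves} on $\cC_R$, so limits, colimits and tensor products are computed on sections. We write $R\sHom(E,E')$ for the presheaf whose value at $R'$ is the derived Hom over $\cC_{R'}$. Without a subscript it is taken over $\Z$.

Let $\cO$ be the presheaf $R'\mapsto R'$. Put $\A=W(\cO^\flat)$, and let $J$ be the kernel of the surjection $\theta\colon\A\to\cO$. Choose a perfectoid ring $S\to R$ and a generator $\xi$ of $\ker(A_{\mathrm{inf}}(S)\to S)$, and set $\tilxi=\varphi(\xi)$. For an $\A$-complex $E$ we write $E/x$ for the cofiber of $x$, and $\varphi_*E$ for the restriction of scalars along the automorphism $\varphi$ of $\A$. A bar denotes ordinary reduction modulo $p$.

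Let $\N^i=\varphi^{-1}(\tilxi^i\prism)$ be the Nygaard filtration, with $\N^i=\prism$ for $i\leq 0$. Its Rees algebra is
$$
\cR=\bigoplus_{i\in\Z}\N^i .
$$
It contains the elements $t=1\in\cR^{-1}$ and $u=\xi\in\cR^1$. We put $C^\bullet=\cR/t$, so that $C^i=\N^i/\N^{i+1}$. We use the following facts, cf.\ \cite[Lemma 4.25]{BMS2} and \cite[\S 7, Theorem 12.2]{BS}.

\begin{enumerate}
\item[(F1)] The $\cO$-module $V:=(L_{\cO/S})^\wedge_p[-1]$ is $p$-completely flat. We write $\Gamma^j$ for its $p$-completed $j$-th divided power.
\item[(F2)] The $\A$-algebra $\prism$ is $\tilxi$-torsion free and derived $(p,\xi)$-complete, and $C^0=\cO$. The map $\varphi/\tilxi^i$ identifies $C^i$ with the $i$-th step of the conjugate filtration of $\varphi_*(\prism/\tilxi)$. This filtration is exhaustive after $p$-completion. The inclusion $C^{i-1}\subseteq C^i$ is multiplication by $u$, and $C^\bullet/u=\Gamma^\bullet$ as graded rings.
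\item[(F3)] The inclusion $J\subseteq\N^1$ identifies $C^1$ with the $p$-completion of $J/J^2$. The induced map $\cl\colon J\to V$ is the natural one.
\end{enumerate}

In particular there is an exact sequence of flat $\bO$-modules
\begin{equation}\label{eq:C1}
0\to\bO\xrightarrow{u}\bC^1\to\bV\to 0 .
\end{equation}
Since $L_{\cO/\A}\otimes^{\mathbb{L}}_\cO\bO=\bC^1[1]$, Quillen's fundamental spectral sequence \cite{Qu} gives
\begin{equation}\label{eq:tor}
\mathrm{Tor}^\A_m(\cO,\bO)=\Lambda^m\bC^1,\qquad \mathrm{Tor}^\A_m(J,\bO)=\Lambda^{m+1}\bC^1 .
\end{equation}

\begin{definition}
A \emph{basic module} is one of the graded $\cR$-modules
$$
G^\bullet=p^m\Gamma^\bullet/p^{m+1}\Gamma^\bullet,\qquad m\geq 0 .
$$
\end{definition}

The module $C^\bullet$ is obtained from basic modules by shifts of the grading, extensions and derived inverse limits: filter first by powers of $u$ and then by powers of $p$. Filtering by powers of $t$, the same holds for the Nygaard completion
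$$
\widehat\cR=\varprojlim_a\cR/t^a=\bigoplus_i\hN^i .
$$
Now $D^{\geq m}$ is stable under extensions and limits. So a natural map between limit preserving functors of a graded module is an $m$-equivalence for $C^\bullet$ and $\widehat\cR$ as soon as it is one for all shifted basic modules. We call this \emph{d\'evissage in the target}.

We use the following description of $F$-gauges, cf.\ \cite[\S 6.1]{Bh}. An $F$-gauge $M$ over $R$ consists of a perfect complex $M^\bullet$ of graded $\cR(R)$-modules and an isomorphism
$$
\Big(M^\bullet\otimes_{\cR,\varphi}\bigoplus_{i\in\Z}\tilxi^i\prism\Big)^0\cong M^{-\infty}:=\varinjlim_t M^i
$$
of complexes over $\prism_R$. By base change we regard each $M^i$ as a presheaf. There are $\A$-linear maps
$$
\can\colon M^0\to M^{-\infty},\qquad \varphi_M\colon M^0\to\varphi_*M^{-\infty},
$$
and $T(M)=\fib(\can-\varphi_M)$. An $F$-gauge on $X$ is a compatible family of such objects over $\cC_X$. In that case $T(M)$ satisfies quasi-syntomic descent, and
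$$
R\Hom(M,M')=R\Gamma(X,T(M^\vee\otimes M')).
$$

Let $\cR(n)$ be the free module with $\cR(n)^i=\N^{n+i}$. It underlies $\cO\{n\}$. An $F$-gauge has amplitude in $[a,b]$ if, locally, $M^\bullet$ is represented by a complex of finite sums of modules $\cR(n)$ placed in degrees $[a,b]$. It is effective if only $n\geq 0$ is needed. By the graded Nakayama lemma both conditions can be read off from the base change of $M^\bullet$ to $R$, so they are the usual ones.

When working over $R$ we assume that such a complex exists over $R$ itself. Suppose that a contravariant exact functor of $M^\bullet$ sends $\cR(n)$ into $D^{\geq m}$ for all $n\geq 0$. Then it sends effective objects of amplitude $\leq b$ into $D^{\geq m-b}$. We call this \emph{d\'evissage in $M$}.

The next two lemmas are standard for the twists $\cO\{n\}$, cf.\ \cite{BMS2,BL}. Put $\widehat M^\bullet=M^\bullet\otimes_\cR\widehat\cR$.

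\begin{lemma}\label{lem:complete}
The map $T(M)\to\fib(\can-\varphi_M\colon\widehat M^0\to\widehat M^{-\infty})$ is an equivalence.
\end{lemma}
\begin{proof}
As $\prism$ is $\tilxi$-adically complete, Frobenius extends to maps $\hN^i\to\tilxi^i\prism$. Hence $\varphi_M$ extends to a map $\widehat M^0\to M^{-\infty}$, which defines the Frobenius of $\widehat M$. So $\varphi_M$ induces the zero map
$$
\fib(M^0\to\widehat M^0)\to\fib(M^{-\infty}\to\widehat M^{-\infty}).
$$
The map $\can$ induces an equivalence between these fibers, because $\cR/t=\widehat\cR/t$.
\end{proof}

\begin{lemma}\label{lem:contract}
For $a\gg0$, the restriction of $\varphi_M$ to $M^a/p$ factors as $\can\circ\psi$. Here $\psi=\xi\psi'$ for a $\varphi$-semilinear endomorphism $\psi'$ of $M^a/p$, and $1-\psi$ is an automorphism of $M^a/p$.
\end{lemma}
\begin{proof}
Choose $h\geq0$ with $M^{-h}=M^{-\infty}$, and let $a>h$. The map $u^{a+h}\colon M^{-\infty}\to M^a$ satisfies $\can\circ u^{a+h}=\xi^{a+h}$. On $M^a$ we have $\varphi_M=\tilxi^a\varphi_a$ for a semilinear map $\varphi_a\colon M^a\to M^{-\infty}$, and $\tilxi\equiv\xi^p$ modulo $p$. We may therefore take
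$$
\psi=\xi^{(p-1)a-h}u^{a+h}\varphi_a .
$$
This map strictly raises the $\xi$-adic filtration of $M^a/p$, which is complete. So $1-\psi$ is invertible.
\end{proof}

\section{Extensions of $\A$ and $J$}\label{sec:breen}

We now compute additive maps from $\A$ and $J$ to a basic module $G^\bullet$. The method, by Eilenberg--MacLane objects, is that of Breen \cite{Br1,Br2}.

Let $x_0,x_1\colon\A\to\bO$ be the reductions of the first two Witt coordinates. For $k\in\Z$ let $\theta_k\colon\A\to\bO$ be the reduction of $\theta\circ\varphi^k$. Thus $\theta_k=x_0^{p^k}$.

\begin{proposition}\label{prop:breen}
For $0<i<c$ we have $\sExt^i(\A,G^l)=\sExt^i(J,G^l)=0$. Moreover,
\begin{align*}
\sHom(\A,G^l)&=\bigoplus_{k\in\Z}G^l\,\theta_k,\\
\sHom(J,G^l)&=\bigoplus_{k<0}G^l\,\theta_k\ \oplus\ G^{l-1}\,\cl\ \oplus\ \bigoplus_{k\geq1}G^l\,x_1^{p^{k-1}} .
\end{align*}
\end{proposition}
\begin{proof}
We compute sections over $R'\in\cC_R$. Let $E$ be $\A$ or $J$.

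\emph{Step 1: reduction to a Hopf algebra over $\F_p$.} Write a Witt vector as $\sum p^i[y_i]$. Then $\A$ is represented by $P=R'\langle y_0^{1/p^\infty},y_1^{1/p^\infty},\dots\rangle$, and $J$ by $P/(\sum p^iy_i)$. Modulo each power of $p$ the equation is monic in $y_0$. So both rings, and their completed tensor powers, are quasi-syntomic over $R'$ and lie in $\cC_{R'}$.

Modulo $p$ the two rings are the base changes of the Hopf algebras
$$
B_\A=\F_p[x_0^{1/p^\infty},x_1^{1/p^\infty},\dots]\qquad\text{and}\qquad B_\A/(x_0).
$$
Here $x_i=y_i^{p^i}$, and the group law is Witt vector addition.

By the transitivity triangle, the value of $V$ on $\A^m$ is the base change of $V(R')$. Its value on $J^m$ is the sum of this base change and the free module on the classes $\cl(j_1),\dots,\cl(j_m)$ of the universal elements. Put $B_J=B_\A/(x_0)\otimes\Gamma_{\F_p}(z)$, where $z$ is primitive of degree one and stands for $\cl$. By flatness,
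\begin{equation}\label{eq:kunneth}
G^\bullet(E^m)=G^\bullet(R')\otimes_{\F_p}B_E^{\otimes m}.
\end{equation}
This is compatible with all maps $E^m\to E^{m'}$ given by integer matrices.

\emph{Step 2: the coalgebra $B_E$.} Give $x_i$ weight $p^i$. Then $B_\A$ is the union of the connected graded Hopf algebras of finite type
$$
B_r=\F_p[x_0^{1/p^r},x_1^{1/p^r},\dots].
$$
The Verschiebung, given by $x_i\mapsto x_{i-1}$ and $x_0\mapsto0$, is surjective on $B_r$ and on $B_r/(x_0)$. So the graded duals of these Hopf algebras have injective Frobenius. By Borel's structure theorem \cite[Theorem 7.11]{MiMo} they are polynomial algebras. The graded dual of $\Gamma_{\F_p}(z)$ is polynomial as well.

Now compare Poincar\'e series. The dual of $B_r$ has one generator in each weight $p^k$, $k\geq -r$. The same holds for $B_r/(x_0)$, with $k=0$ omitted. Hence the primitive elements $x_0^{p^k}$, $k\in\Z$, form a basis of the primitives of $B_\A$. Likewise $x_0^{p^k}$ ($k<0$), $z$ and $x_1^{p^{k-1}}$ ($k\geq1$) form a basis of the primitives of $B_J$. With \eqref{eq:kunneth} this gives the formulas for $\sHom$.

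\emph{Step 3: higher $\Ext$ groups.} Consider the simplicial presheaf $K(E,2)=E\otimes\widetilde{\Z}[S^2]$. By \eqref{eq:kunneth}, its cohomology with values in $G^\bullet$ is $G^\bullet(R')$ tensored with the cohomology of a cosimplicial vector space. The latter depends only on the coaugmented coalgebra $B_E$.

By Step 2 this cosimplicial vector space is a filtered colimit of graded duals of simplicial algebras $\Sym(L\otimes\widetilde{\Z}[S^2])$, for graded vector spaces $L$. The homotopy of such an algebra is $\Gamma^n(L)$ in degree $2n$. Therefore $H^*(K(E,2),G^l)$ is concentrated in even degrees. An integer $g$ acts on $K(E,2)$ as a self-map of $S^2$ of degree $g$, so it acts on $H^{2n}$ by $g^n$.

As $E$ is torsion free, $H_{2n}(K(E,2),\Z)=\Gamma^n_\Z(E)$ and the odd homology vanishes. We get a spectral sequence
$$
E_2^{i,2n}=\Ext^i(\Gamma^n_\Z(E),G^l)\Rightarrow H^{i+2n}(K(E,2),G^l).
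$$
The row $n=0$ splits off, and $g$ acts on the $n$-th row by $g^n$.

Take for $g$ a primitive root modulo $p$. Then the differentials from the rows $2\leq n<p$ to the row $n=1$ vanish. Those from the rows $n\geq p$ land in $E^{i,2}$ with $i\geq 2p-1$. So for $i<c$ the group $\Ext^i(E,G^l)$ embeds into the part of $H^{i+2}$ on which $g$ acts as the scalar $g$. This part is zero for $0<i<c$.
\end{proof}

Fix $l$ and write $G=G^l$. Let $G_k$ be $G$, regarded as an $\A$-module through $\theta_k$. For $\Sigma\subseteq\Z$ put
$$
G_\Sigma=\bigoplus_{k\in\Sigma}G_k .
$$
Then $G_0=G$ and $\varphi_*G_\Sigma=G_{\Sigma+1}$. For $k\geq0$ the module $G_k$ is an $\bO$-module through the $k$-th power of Frobenius. In particular $\xi$ and $\tilxi$ kill $G_{\geq0}$. Finally put $J_0=J/\xi\A$.

\begin{corollary}\label{cor:breen}\leavevmode
\begin{enumerate}
\item For an $\A$-complex $E\in D^{\leq0}$, the sum map $G_\Z\to G$ induces a $c$-equivalence $R\sHom_\A(E,G_\Z)\to R\sHom(E,G)$.
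\item For an $\cO$-complex $E\in D^{\leq0}$ we have $R\sHom_\A(E,G_{<0})\in D^{\geq c+1}$.
\item Multiplication $G^{l-1}\to R\sHom_\A(J,G^l)$ is a $c$-equivalence.
\item We have $R\sHom_\A(J_0,G_{\geq1})\in D^{\geq c}$.
\end{enumerate}
\end{corollary}
\begin{proof}
The proposition says that $G_\Z\to R\sHom(\A,G)$ is a $c$-equivalence of $\A$-modules. So (1) follows by adjunction.

Apply (1) to $J$. We find that $\sExt^i_\A(J,G_\Sigma)=0$ for $0<i<c$ and every $\Sigma$. For $a\in\A$ and $j\in J$ one has $x_1(aj)=\theta_1(a)x_1(j)$. Hence the $k$-th summand of $\sHom(J,G)$ in the proposition is exactly $\sHom_\A(J,G_k)$. For $k=0$ this gives (3).

For $k<0$, restriction from $\A$ to $J$ is bijective on $\sHom_\A(-,G_k)$. Thus $R\sHom_\A(\cO,G_{<0})\in D^{\geq c+1}$, and (2) follows by adjunction.

For $k\geq1$, restriction from $J$ to $\xi\A$ is bijective, because $x_1(\xi)$ is a unit. This gives (4).
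\end{proof}

\section{Polynomial functors of the conormal module}\label{sec:poly}

The purpose of this section is to show that $G_{\geq0}$ cannot tell $\prism$ from $\A$ in low degrees.

Let $F$ be a strict polynomial functor of finite type over $\F_p$, homogeneous of degree $d$, cf.\ \cite{FS}. It can be evaluated on the flat $\bO$-module $\bV$. The result $F(\bV)$ is flat, and it is exact in $F$. We write $I^{(r)}$ for the $r$-th Frobenius twist of the identity functor $I$. The \emph{multilinear part} of $F$ is the weight $(1,\dots,1)$ subspace of $F(\F_p^d)$.

Steinberg's tensor product theorem (see \cite{To} for its form for functors) says that every simple functor is a tensor product
$$
L_0\otimes L_1^{(1)}\otimes L_2^{(2)}\otimes\cdots .
$$
Here each $L_r$ is a simple quotient of a tensor power of $I$, and so has non-zero multilinear part.

\begin{lemma}\label{lem:poly}
Let $F$ have positive degree.
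\begin{enumerate}
\item We have $R\sHom_{\bO}(F(\bV),G_{\geq1})\in D^{\geq c}$.
\item If the multilinear part of $F$ is zero, then $R\sHom_{\bO}(F(\bV),G_0)\in D^{\geq c}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1) put $H=G_{\geq1}$ and $s=0$. In case (2) put $H=G_0$ and $s=1$. Let $\mathcal{P}$ be the class of functors allowed in the statement. It is stable under subquotients. For $r\geq s$ it contains all functors $I^{(r)}\otimes F'$, and the $r$-th twists of all functors of positive degree. By Steinberg's theorem, every simple object of $\mathcal{P}$ is a quotient of some $I^{(r)}\otimes F'$ with $r\geq s$.

Call an $\bO$-complex $E$ \emph{$a$-small} if $R\sHom_{\bO}(E,H)\in D^{\geq a}$. By adjunction this property is preserved by tensoring with a flat module. We prove by induction on $a\leq c$ that $F(\bV)$ is $a$-small for all $F\in\mathcal{P}$. The case $a=0$ is clear, so assume the claim for some $a<c$.

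Let $U=J_0\otimes^{\mathbb{L}}_\A\bO$. By \eqref{eq:C1} and \eqref{eq:tor} we have $\pi_0U=\bV$. For $m\geq1$, the module $\pi_mU$ is an extension of $\Lambda^{m+1}\bV$ by $\Lambda^m\bV$.

Let $r\geq s$, and let $U^{(r)}$ be the pullback of $U$ along the $r$-th power of Frobenius. Since $\varphi^r_*H$ is a summand of $G_{\geq1}$, Corollary \ref{cor:breen}(4) shows that $U^{(r)}$ is $c$-small. By flatness, the homotopy modules of $U^{(r)}$ are the $r$-th twists of those of $U$. So $\tau_{\geq1}U^{(r)}$ is $(a+1)$-small by induction.

It follows that $I^{(r)}(\bV)=\cofib(\tau_{\geq1}U^{(r)}\to U^{(r)})$ is $(a+1)$-small. Hence so is $(I^{(r)}\otimes F')(\bV)$ for every $F'$.

If $F\in\mathcal{P}$ is simple, choose an exact sequence
$$
0\to F''\to I^{(r)}\otimes F'\to F\to0
$$
with $r\geq s$. Then $F''\in\mathcal{P}$, so $F''(\bV)$ is $a$-small and $F(\bV)$ is $(a+1)$-small. A general $F\in\mathcal{P}$ has finite length, which completes the induction.
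\end{proof}

Put $Q=\cofib(\A\to\prism)$.

\begin{lemma}\label{lem:Q}
The complexes $R\sHom_\A(\Gamma^j,G_{\geq1})$, for $j\geq1$, and $R\sHom_\A(Q,G_{\geq0})$ lie in $D^{\geq c}$.
\end{lemma}
\begin{proof}
By \eqref{eq:tor}, the homotopy modules of $\Gamma^j\otimes^{\mathbb{L}}_\A\bO$ are $\Gamma^j(\bV)\otimes\Lambda^m\bC^1$. So the first claim follows from Lemma \ref{lem:poly}(1).

The complex $\varphi_*(Q/\tilxi)$ is the cofiber of the composite
$$
\A/\xi\to\cO=C^0\to\varphi_*(\prism/\tilxi).
$$
The first arrow has cofiber $J_0[1]$. By (F2), the cofiber of the second is the $p$-completion of a colimit of iterated extensions of the $\Gamma^j$, $j\geq1$. The completion is invisible to a target killed by $p$. Together with Corollary \ref{cor:breen}(4) this gives
$$
R\sHom_\A(Q/\tilxi,G_{\geq0})=R\sHom_\A(\varphi_*(Q/\tilxi),G_{\geq1})\in D^{\geq c}.
$$
As $\tilxi$ kills $G_{\geq0}$, the cohomology of this complex surjects onto that of $R\sHom_\A(Q,G_{\geq0})$.
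\end{proof}

\begin{proposition}\label{prop:frob}
For $n\geq0$, the divided Frobenius $\varphi/\tilxi^n\colon\N^n\to\varphi_*\prism$ induces a $(c-1)$-equivalence
$$
R\sHom_\A(\prism,G_{\geq0})\to R\sHom_\A(\N^n,G_{\geq1}).
$$
\end{proposition}
\begin{proof}
Write $h=R\sHom_\A(-,G_{\geq1})$. Put
$$
Y=\cofib(\xi^n\colon\A\to\N^n),\qquad H^j=\cofib(u\colon\N^{j-1}\to\N^j).
$$
Then $Y$ is an iterated extension of $Q,H^1,\dots,H^n$. There are fiber sequences
$$
J_0\to H^1\to Q/\xi,\qquad H^{j+1}\to H^j\to\Gamma^j .
$$
Now use Lemma \ref{lem:Q} and Corollary \ref{cor:breen}(4). The first sequence gives $h(H^1)\in D^{\geq c}$. The second gives inductively $h(H^j)\in D^{\geq c-1}$ for all $j\geq1$. So $h(Y)\in D^{\geq c-1}$.

The divided Frobenius restricts, along $\xi^n\colon\A\to\N^n$, to the isomorphism $\varphi\colon\A\to\varphi_*\A$. Hence the map in the statement has the same cofiber as the map
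$$
R\sHom_\A(Q,G_{\geq0})=h(\varphi_*Q)\to h(Y).
$$
The source lies in $D^{\geq c}$ and the target in $D^{\geq c-1}$.
\end{proof}

\section{Linear maps between Nygaard steps}\label{sec:linear}

Here we show that, in low degrees, all $\A$-linear maps $\N^n\to\hN^i$ are multiplications. We need a classical fact about the symmetric groups $\Sigma_m$.

\begin{lemma}\label{lem:sym}
The homology and cohomology of $\Sigma_m$ with coefficients in $\F_p$ vanish in degrees $0<j<2p-3$. If $p$ is odd and $m\geq2$, those with coefficients in the sign character vanish in degrees $j<2p-2-m$.
\end{lemma}
\begin{proof}
For $m<p$ this is clear. For $m=p$ one takes invariants in $H^*(\Z/p,\F_p)$ under the normalizer. The first class of positive degree then occurs in degree $2p-3$ for trivial coefficients. The first class for the sign character occurs in degree $p-2$. For $m>p$, the subgroup $\Sigma_p\wr\Sigma_{\lfloor m/p\rfloor}$ has index prime to $p$. One concludes by its Hochschild--Serre spectral sequence and induction on $m$.
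\end{proof}

For a free module $E$, the representation $E^{\otimes m}$ is a sum of permutation modules on cosets of Young subgroups. The lemma and the K\"unneth formula therefore give the following for free $E$, and hence for every flat $\bO$-module $E$.

\begin{enumerate}
\item[(S1)] The homotopy orbits $(E^{\otimes m})_{h\Sigma_m}$ have $\pi_0=\Sym^mE$, and $\pi_j=0$ for $0<j<c-1$.
\item[(S2)] For odd $p$, the homotopy orbits $(E^{\otimes m}\otimes\sgn)_{h\Sigma_m}$ have $\pi_0=\Lambda^mE$, and $\pi_j=0$ for $0<j<c-m$.
\end{enumerate}

\begin{proposition}\label{prop:graded}
For $n\geq0$ and $l\in\Z$, multiplication $C^{l-n}\to R\sHom_\cO(C^n,C^l)$ is a $(c-1)$-equivalence.
\end{proposition}
\begin{proof}
By d\'evissage in the target it is enough to treat the map
$$
G^{l-n}\to R\sHom_{\bO}(\bC^n,G^l)
$$
for a basic module $G^\bullet$. In this proof all $\sExt$ are taken over $\bO$, and we put $E=\bC^1$.

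\emph{The case $n=1$.} We show by induction on $1\leq a\leq c$ that $G^{l-1}\to R\sHom(E,G^l)$ is an $a$-equivalence for all $l$. Let $U=J\otimes^{\mathbb{L}}_\A\bO$, so that $\pi_{m-1}U=\Lambda^mE$. By Corollary \ref{cor:breen}(3), the map $G^{l-1}\to R\sHom(U,G^l)$ is a $c$-equivalence. This settles $a=1$.

Assume the claim for some $a<c$. By adjunction,
\begin{equation}\label{eq:tensor}
G^{l-m}\to R\sHom(E^{\otimes m},G^l)
\end{equation}
is an $a$-equivalence for all $m$. It is $\Sigma_m$-equivariant for the trivial action on the source, since $\Gamma^\bullet$ is commutative.

Let $2\leq m\leq a$, which can only occur for odd $p$. By (S2), \eqref{eq:tensor} and Lemma \ref{lem:sym},
$$
\sExt^{a-m}(\Lambda^mE,G^l)=H^{a-m}(\Sigma_m,G^{l-m}\otimes\sgn)=0 .
$$
Thus $\sExt^{a-1}(\tau_{\geq1}U,G^l)=0$. So $\sExt^a(E,G^l)$ injects into $\sExt^a(U,G^l)=0$, which completes the induction.

\emph{The general case.} We now know that \eqref{eq:tensor} is a $c$-equivalence. By (S1) and Lemma \ref{lem:sym}, the map $G^{l-n}\to R\sHom(\Sym^nE,G^l)$ is a $(c-1)$-equivalence.

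Consider the map of graded rings $\Sym^\bullet E\to\bC^\bullet$. The element $u$ is a non-zero divisor on both sides. Modulo $u$ the map becomes the canonical one, $\Sym^\bullet\bV\to\Gamma^\bullet(\bV)$. The map of functors $\Sym^j\to\Gamma^j$ is bijective on multilinear parts, so Lemma \ref{lem:poly}(2) applies to its kernel and cokernel. Hence
$$
\sExt^i(\bC^n,G^l)\to\sExt^i(\Sym^nE,G^l)
$$
is injective for $i<c$. This gives the required vanishing for $0<i<c-1$. In degree $0$ the map is also surjective, because multiplication by sections of $G^{l-n}$ is defined on $\bC^n$.
\end{proof}

\begin{proposition}\label{prop:linear}
For $n\geq0$ and $i\in\Z$, multiplication
$$
\hN^{i-n}\to R\sHom_\A(\N^n,\hN^i)
$$
is a $(c-1)$-equivalence.
\end{proposition}
\begin{proof}
Lemma \ref{lem:Q} and d\'evissage in the target give $R\sHom_\A(Q,\hN^i)\in D^{\geq c}$. This is the case $n=0$.

In the same way, Corollary \ref{cor:breen}(3) shows that $\hN^{i-1}\to R\sHom_\A(J,\hN^i)$ is a $c$-equivalence. Consequently the extension
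\begin{equation}\label{eq:ext}
0\to\hN^i\to\hN^{i-1}\to C^{i-1}\to0
\end{equation}
induces a $(c+1)$-equivalence $C^{i-1}[-1]\to R\sHom_\A(\cO,\hN^i)$. By adjunction,
$$
\sExt^j_\A(C^n,\hN^i)=\sExt^{j-1}_\cO(C^n,C^{i-1})\qquad(j\leq c).
$$
By Proposition \ref{prop:graded} this is $C^{i-1-n}$ for $j=1$, and zero for all other $j\leq c-1$.

Now assume the statement for $n$, and use the exact sequence
$$
0\to\N^{n+1}\to\N^n\to C^n\to0 .
$$
It gives $\sExt^j_\A(\N^{n+1},\hN^i)=0$ for $0<j\leq c-2$. It also gives an exact sequence
$$
0\to\hN^{i-n}\to\sHom_\A(\N^{n+1},\hN^i)\xrightarrow{\partial}C^{i-1-n}.
$$
Multiplication by $x\in\hN^{i-n-1}$ maps the extension $\N^n$ of $C^n$ to the extension \eqref{eq:ext}. So $\partial$ sends this multiplication to the class of $x$, up to sign. It follows that $\sHom_\A(\N^{n+1},\hN^i)=\hN^{i-n-1}$.
\end{proof}

\section{Full faithfulness of syntomic cohomology}\label{sec:proof}

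We can now carry out the cancellation of the semilinear terms and prove the main theorems.

\begin{proposition}\label{prop:telescope}
Let $M$ be an effective $F$-gauge over $R$ of amplitude $\leq0$. Let $G$ be a graded piece of a basic module. Restriction along $T(M)\to M^0$ is a $(c-1)$-equivalence
$$
R\sHom_\A(M^0,G)\to R\sHom(T(M),G).
$$
\end{proposition}
\begin{proof}
As $R$ is arbitrary, it suffices to consider sections over $R$. Write $h_\Sigma(E)=R\Hom_\A(E,G_\Sigma)$. The map $\can^*$ sends $h_\Sigma(M^{-\infty})$ to $h_\Sigma(M^0)$, while $\varphi_M^*$ sends it to $h_{\Sigma+1}(M^0)$. Both are compatible with the maps $h_\Z(E)\to R\Hom(E,G)$. Put
$$
Z=\cofib\big(\can^*-\varphi_M^*\colon h_\Z(M^{-\infty})\to h_\Z(M^0)\big).
$$
By Corollary \ref{cor:breen}(1), the map $Z\to R\Hom(T(M),G)$ is a $(c-1)$-equivalence.

The map $\can^*-\varphi_M^*$ preserves the summands $h_{\geq0}$. So the cofiber of $h_0(M^0)\to Z$ is an extension of the cofibers of the two induced maps
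$$
\alpha\colon h_{\geq0}(M^{-\infty})\to h_{\geq1}(M^0),\qquad
\beta\colon h_{<0}(M^{-\infty})\to h_{<0}(M^0).
$$
It remains to show that $\alpha$ and $\beta$ are $(c-1)$-equivalences.

\emph{The map $\alpha$.} By Proposition \ref{prop:frob} and d\'evissage in $M$,
$$
\varphi_M^*\colon h_{\geq0}(M^{-\infty})\to h_{\geq1}(M^0)
$$
is a $(c-1)$-equivalence. The same then holds for each summand $h_k(M^{-\infty})\to h_{k+1}(M^0)$.

By Lemma \ref{lem:Q} and d\'evissage in $M$, the map $R\Hom_\prism(M^{-\infty},G_{\geq0})\to h_{\geq0}(M^{-\infty})$ is a $c$-equivalence. Here $\prism$ acts on $G_{\geq0}$ through $\bO$. Since $M^{-\infty}$ is perfect, it follows that for $i\leq c-1$ every class in $H^ih_{\geq0}(M^{-\infty})$ is a finite sum
$$
x=x_0+\dots+x_m,\qquad x_k\in H^ih_k(M^{-\infty}).
$$
The component of $\alpha(x)$ in $h_{m+1}$ is $-\varphi_M^*x_m$. So $H^i(\alpha)$ is injective for $i\leq c-1$.

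For $i\leq c-2$, every class in the target is of the form $\varphi_M^*x$. The class $\varphi_M^*x+\alpha(x)$ only has components $k$ with $1\leq k\leq m$. It is therefore $\varphi_M^*x'$, where $x'$ only has components $k\leq m-1$. Induction on $m$ shows that $H^i(\alpha)$ is surjective.

\emph{The map $\beta$.} Let $i\leq c-1$, and choose $a$ and $\psi$ as in Lemma \ref{lem:contract}. The cofibers of $M^a\to M^0$ and $M^0\to M^{-\infty}$ are finite iterated extensions of the $\cO$-complexes $\cofib(M^{j+1}\to M^j)\in D^{\leq0}$. By Corollary \ref{cor:breen}(2), restriction gives isomorphisms
$$
H^ih_{<0}(M^{-\infty})\cong H^ih_{<0}(M^0)\cong H^ih_{<0}(M^a).
$$
Since $G$ is killed by $p$, the map $\psi$ acts on $h_\Z(M^a)$ and on $R\Hom(M^a,G)=R\Hom_{\F_p}(M^a/p,G)$, compatibly. Under the isomorphisms above, $H^i(\beta)$ is the map induced by $1-\psi^*$ on the quotient
$$
H^ih_{<0}(M^a)=H^ih_\Z(M^a)/H^ih_{\geq0}(M^a).
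$$
Now $1-\psi^*$ is bijective on $H^ih_\Z(M^a)=\Ext^i(M^a,G)$, because $1-\psi$ is an automorphism. It is the identity on $H^ih_{\geq0}(M^a)$, because $\psi=\xi\psi'$ and $\xi$ kills $G_{\geq0}$. Hence it is bijective on the quotient.
\end{proof}

\begin{theorem}\label{thm:dual}
Let $M$ be an effective $F$-gauge over $R$ of amplitude $\leq b$. For every $i\in\Z$, evaluation
$$
\widehat{(M^\vee)}{}^i\to R\sHom(T(M),\hN^i)
$$
is a $(2p-3-b)$-equivalence.
\end{theorem}
\begin{proof}
After a shift we may assume $b=0$. The map is the composite
$$
R\sHom_\cR(M^\bullet,\widehat\cR)^i\to R\sHom_\A(M^0,\hN^i)\to R\sHom(T(M),\hN^i).
$$
The first arrow is a $(c-1)$-equivalence by Proposition \ref{prop:linear} and d\'evissage in $M$. The second is one by Proposition \ref{prop:telescope} and d\'evissage in the target.
\end{proof}

The presheaves $\hN^i$ are sheaves without higher cohomology on $\cC_R$, by \cite{BMS2}. So $R\sHom(-,\hN^i)$ is the same for presheaves and for sheaves, and Theorem \ref{thm:B} follows.

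\begin{theorem}\label{thm:main}
Let $M$ be an effective $F$-gauge on $X$ of amplitude $\leq b$, and let $M'$ be an $F$-gauge on $X$ of amplitude $\geq a$. The natural map
$$
T(M^\vee\otimes M')\to R\sHom(T(M),T(M'))
$$
in $D(X)$ is a $(2p-3+a-b)$-equivalence.
\end{theorem}
\begin{proof}
The claim is local, so we may work over $R\in\cC_X$. Since $T(M')$ satisfies descent and is bounded below, the right hand side can be computed in presheaves on $\cC_R$. Put $M''=M^\vee\otimes M'$ and $m=2p-3+a-b$.

Apply Theorem \ref{thm:dual} to the terms of a complex of free modules in degrees $\geq a$ representing $M'^\bullet$. We find that
$$
\widehat{M''}{}^i\to R\sHom(T(M),\widehat{M'}{}^i)
$$
is an $m$-equivalence for every $i$. This includes $i=-\infty$, as both sides are constant for $i\ll0$.

The evaluation map $M''\otimes M\to M'$ is a map of $F$-gauges, and $\can$ and $\varphi_M$ agree on $T(M)$. Hence the maps for $i=0$ and $i=-\infty$ intertwine the operators $\can-\varphi$ of $M''$ and $M'$. The induced map on fibers is again an $m$-equivalence. By Lemma \ref{lem:complete} it is the map in the statement.
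\end{proof}

Taking global sections gives Theorem \ref{thm:A}. For its last assertions, note that for odd $p$ we have $2p-3\geq2$ and $2p-5\geq1$.

\begin{proof}[Proof of Corollary \ref{cor:cancel}]
Apply Theorem \ref{thm:main} to $M=\cO\{m\}$, with $M'=\cO\{n\}$ or $M'=\cO\{n\}/p^r$. Then use that the $\Z_p(n)$ are $p$-torsion free sheaves in degree $0$ \cite[Theorem 14.1]{BS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:trace}]
By \cite[Corollary 6.9]{CMM}, \cite{BMS2} and \cite{BS}, the trace identifies $K_{2n}(-;\Z_p)$ with the sheaf $\Z_p(n)$ on quasi-regular semiperfectoid rings. Moreover $\pi_{2m}\TC^-(-;\Z_p)=\hN^m\{m\}$. So the first claim is Theorem \ref{thm:dual} for $M=\cO\{n\}$.

Over $\Z_p^{\mathrm{cycl}}$ we trivialize the twists as in \cite{ALB1}. By the first claim, a natural additive map $K_{2n}(-;\Z_p)\to\widehat\prism$ is $\lambda$ times the trace, for some $\lambda\in\widehat\prism_R$. The trace is multiplicative, so by \cite{ALB1} this map sends $x_1\cdots x_n$ to $\lambda\prod_i\log_q([x_i]_\theta)$.

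By \cite{ALB1} and the case $n=1$, the $\widehat\prism$-module $\sHom(T_p\mathbb{G}_m,\widehat\prism)$ is free on $\log_q([-]_\theta)$. Iterating, the multi-additive maps $(T_p\mathbb{G}_m)^n\to\widehat\prism$ form a free module on the product of the $q$-logarithms. Thus the values on products determine $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:FJ}]
Here $\cR(k)=W(k)[t,u]/(tu-p)$, and a $\varphi$-gauge of finite type is an $F$-gauge whose underlying complex is a finitely generated graded module $M^\bullet$. The sequence $(t,u)$ is regular, with quotient $k$. So $M^\bullet$ has a minimal free resolution of length at most $2$, whose generators are given by the Koszul homology of $(t,u)$.

By assumption $u\colon M^i\to M^{i+1}$ is bijective for $i\geq0$. Hence the Koszul complex is acyclic in graded degrees $i\geq1$. Thus $M$ is effective of amplitude in $[-2,0]$, and Theorem \ref{thm:A} applies.
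\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
The prismatic cohomology of $Y$ is a perfect $F$-gauge $\mathcal{H}(Y)$ on $X$, cf.\ \cite{GL,MM}, and $T(\mathcal{H}(Y)\{n\})=Rf_*\Z_p(n)$. The base change of its graded complex to $R$ is $\bigoplus_iR\Gamma(Y_R,\Omega^i)[-i]$, with the $i$-th term in graded degree $i$. So $\mathcal{H}(Y)\{n\}$ is effective of amplitude in $[0,2d]$, and likewise for $Y'$. Since $2p-3-2d\geq1$, Theorem \ref{thm:A} shows that $T$ is fully faithful on these objects.
\end{proof}

For a vector bundle $M$, the complex $T(M)$ lies in degrees $0$ and $1$. We finish with a case in which it is a sheaf.

\begin{proposition}\label{prop:discrete}
Suppose that $p=0$ on $X$. Let $M$ be a vector bundle with weights in $[a,b]$, where $a\leq b<pa$. Then $T(M)$ is a $p$-torsion free sheaf in degree $0$.
\end{proposition}
\begin{proof}
We may take $\xi=\tilxi=p$ and $M^\bullet=\bigoplus_j\cR(n_j)e_j$ with $a\leq n_j\leq b$. There is a second basis $(e'_j)$ of $M^{-\infty}$ such that $\varphi_M(xe_j)=p^{-n_j}\varphi(x)e'_j$. By completeness it suffices to show that $\can-\varphi_M$ is surjective modulo $p$.

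Modulo $p$, the map $\varphi_M$ vanishes on $M^1$. So the image contains $\N^{b+1}M^{-\infty}$. Modulo $p$, the map $\can$ vanishes on $pM^{-1}\subseteq M^0$. So by (F2) the image also contains $C^{a-1}e'_j$ for all $j$.

Now $\prism_R/p$ is the divided power envelope of $R^\flat\to R$, cf.\ \cite[\S 8]{BMS2}. It is spanned by elements $y\prod_i\gamma_{k_i}(x_i)$, with $y\in R^\flat$ and $x_i\in\ker(R^\flat\to R)$. Such an element lies in the image of $\N^{b+1}$ if $\sum k_i>b$. It lies in $C^{a-1}$ if $\sum k_i<pa$. As $b<pa$, one of the two cases always occurs. So the map is surjective, and its kernel is $p$-torsion free because $\prism_R$ is.
\end{proof}

\begin{remark}
If $X$ is quasi-compact, the hypothesis $b<pa$ holds for $M\{n\}$ as soon as $n$ is large. Thus in characteristic $p$, including $p=2$, an arbitrary $F$-gauge in vector bundles is determined by the single abelian sheaf $T(M\{n\})$. For $n\gg0$, the morphisms $M\to M'$ of two such $F$-gauges are exactly the morphisms of abelian sheaves $T(M\{n\})\to T(M'\{n\})$.
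\end{remark}

\end{document}
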